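# On Zariski closures of subsets of Hecke orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Sigma$ be a finite set of primes different from $p$. We prove that the Zariski closure of an arbitrary subset of a $\Sigma$-Hecke orbit in a Siegel modular variety over $\overline{\mathbb F}_p$ is a finite union of Tate-linear subvarieties, whatever the Newton polygon. We prove the corresponding statement over every algebraically closed field of characteristic $p$. This sharpens the known density theorems for Hecke orbits on Shimura varieties of Hodge type, and it fails for the full prime-to-$p$ Hecke orbit. The main new ingredient is an equidimensionality theorem for orbit closures of normal subgroups of monodromy groups.

## 1. Introduction

Fix a prime $p$ and an integer $n\ge 3$ prime to $p$. Put $k=\overline{\mathbb F}_p$, and write $\mathcal A=\mathcal A_{g,n}$ for the Siegel modular variety of level $n$ over $\mathbb F_p$. If $\Sigma$ is a set of primes not containing $p$, the *$\Sigma$-Hecke orbit* of a geometric point $x$ consists of the points reached from $x$ by Hecke correspondences at primes in $\Sigma$. It lies in the *central leaf* of $x$, the locally closed subvariety on which the polarised $p$-divisible group is isomorphic to that of $x$ [Oo]. Chai [C95] showed that ordinary prime-to-$p$ Hecke orbits are dense in $\mathcal A_k$, and this was extended as follows.

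**Theorem** (van Hoften [vH]). *In the special fibre of a Shimura variety of Hodge type at a prime of good reduction, every ordinary $k$-point has a Zariski dense prime-to-$p$ Hecke orbit.*

We study what happens when only a part of the orbit is kept.

### 1.1. Main results

Chai and Oort have singled out the *Tate-linear* formal subvarieties of the completion of a central leaf (see §2.3). At an ordinary point they are the subtori of the Serre–Tate torus. We call an irreducible closed subvariety $Z\subset\mathcal A_k$ *Tate-linear* if its generic point lies in a central leaf $C$ and the completion $Z^{/z}$ is Tate-linear at every smooth point $z$ of $Z\cap C$.

This notion has a numerical description. For any irreducible $Z$ that lies generically in a leaf, let $\delta(Z)$ be the sum of the positive $p$-adic slopes of a Frobenius element acting on the Lie algebra of the $\ell$-adic monodromy group of $Z$. Then $\dim Z\le\delta(Z)$, with equality exactly when $Z$ is Tate-linear (Proposition 2.3.2).

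**Theorem I.** *Let $\Sigma$ be a finite set of primes not containing $p$, let $\Omega\supset k$ be an algebraically closed field and let $x\in\mathcal A(\Omega)$. Let $Z\subset\mathcal A_\Omega$ be an irreducible component of the Zariski closure of any subset of the $\Sigma$-Hecke orbit of $x$.*

1. *If $\Omega=k$, then $Z$ is Tate-linear and $\dim Z=\delta(Z)$.*
2. *In general, $Z$ has a model over a finitely generated $k$-subalgebra of $\Omega$ all of whose closed fibres are Tate-linear.*

There is no hypothesis on $p$, or on the Newton polygon, endomorphisms or monodromy of $x$. The restriction on $\Sigma$ cannot be dropped: the statement is false for the set of all primes different from $p$ (Proposition 5.2.1).

Now let $\mathrm{Sh}_G$ be the geometric special fibre of a Shimura variety of Hodge type with hyperspecial level at $p$, together with its finite morphism to $\mathcal A_k$.

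**Corollary.** *Let $\Sigma$ be as in Theorem I. Let $D\subset\mathrm{Sh}_G$ be an irreducible component of the preimage of a central leaf. Let $Z\subset D$ be an irreducible closed subvariety in which the points of the $\Sigma$-Hecke orbit of some $x\in \mathrm{Sh}_G(k)$ are dense. Then $Z=D$ if one of the following holds for some $\ell\neq p$.*

1. *The geometric $\ell$-adic monodromy group of the smooth locus of $Z$ has neutral component $G^{\mathrm{der}}_{\mathbb Q_\ell}$.*
2. *We have $\dim Z>0$, and the characteristic polynomial of the Frobenius of $x$ on $\operatorname{Lie}G_{\mathbb Q_\ell}$ is $(T-1)^rf(T)$ with $f\in\mathbb Q[T]$ irreducible.*

Thus, for $x$ as in (2), the closure of every infinite subset of the $\Sigma$-Hecke orbit contains a component of the leaf. Applied to a whole orbit, (1) gives back van Hoften's theorem. It also gives the continuous part of the Hecke orbit conjecture for $\mathbb Q$-non-basic leaves, which is due to Chai–Oort for Siegel varieties and to D'Addezio–van Hoften [DvH] for Hodge type and odd $p$. Our proof uses their local results.

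Theorem I is a characteristic $p$ form of the André–Pink–Zannier conjecture. In characteristic zero, Orr [Or] treated finite $\Sigma$ for Siegel varieties, and Richard–Yafaev [RY2] proved the conjecture for abelian type. In characteristic $p$ the closest work is that of Lam–Shankar [LS]. They allow all primes different from $p$, but they need $x$ to be an ordinary point over a function field with big monodromy. Their theorem and ours do not imply each other. Hida [Hi] studied the density modulo $p$ of particular sequences of CM points on products of Hilbert modular varieties.

We do not treat isogenies of degree divisible by $p$. Nor do we address Chai's question whether Tate-linear subvarieties come from Shimura subvarieties.

### 1.2. Orbit closures

The heart of the paper is a statement about orbits of groups. Let $Y$ be a smooth connected variety that is unramified over a central leaf. Let $N$ be the group generated by the unipotent elements in some of the almost simple factors of the $\ell$-adic monodromy groups of $Y$, for $\ell\in\Sigma$. If the Hecke correspondences given by $N$ act on $Y$, we call $(Y,N)$ a *Hecke pair*. The precise definition is in §3.1, where we also attach a number $\delta(N)$ to the pair.

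**Theorem II.** *Let $(Y,N)$ be a Hecke pair. The closure of the $N$-orbit of every point of $Y(k)$ is irreducible of dimension $\delta(N)$, and its smooth locus is Tate-linear. For every algebraically closed $\Omega\supset k$, the closure in $Y_\Omega$ of the $N$-orbit of a point of $Y(\Omega)$ has dimension at most $\delta(N)$.*

**1.2.1. An overview of the proof of Theorem II.** Suppose first that the Frobenius of a point generates a maximal torus of the monodromy group. Its endomorphisms then bound the monodromy of its orbit closure. Tate-linearity follows from the local stabiliser principle and the rigidity theorem of Chai–Oort, applied at a point whose Frobenius torus has a large Galois group. Such points are used in the same way in [LS].

The difficulty lies with the remaining points. A $k$-point with a degenerate Frobenius torus, or a transcendental point, could a priori have a larger orbit closure. To exclude this, we cut out a subvariety $F\subset Y$ of codimension at most $\delta(N)$ whose monodromy commutes with $N$. Its $N$-translates have bounded height, so they move in a family of finite type, much as in [Fa]. We show that this family sweeps out $Y$, which forces all orbit closures to have the same dimension.

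### 1.3. A sketch of the proof of Theorem I

The Galois group acts on the points $x_i$ of a Hecke orbit through conjugates $g_i^{-1}\theta g_i$ of a single representation. If these conjugates are unbounded, their rescaled logarithms converge to a nilpotent element, whose exponential is a Hecke symmetry of $Z$. Using all such symmetries, we show that $Z$ is the closure of one orbit of a Hecke pair, and Theorem II applies. The idea of this reduction goes back to Boxall's work on torsion points [Bo]. Unipotent limits of this kind are familiar from [EMS], [RY1] and [Hi].

### 1.4. Outline

Section 2 collects facts about monodromy and Tate-linearity. The results quoted from the preprints [CO], [DvH] and [Gr] are all stated in §2.3.1. Section 3 proves Theorem II, and Section 4 carries out the reduction to orbits. Section 5 proves Theorem I, gives the counterexample for infinite $\Sigma$, and deduces the Corollary.

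## 2. Monodromy groups and Tate-linear subvarieties

In §2.1 and §2.2 we compare monodromy groups at different primes and define $\delta$. In §2.3 we relate $\delta$ to Tate-linearity, and §2.4 records two finiteness statements. Throughout, $A$ is the universal abelian scheme, and $Y$ is a smooth connected $k$-variety with a morphism to $\mathcal A_k$. We descend $Y$ and this morphism to a finite field.

### 2.1. Independence of $\ell$

**2.1.1.** For $z\in Y(k)$ with field of definition $\mathbb F_{q_z}$, let $\pi_z$ be the Frobenius endomorphism of $A_z$. For $\ell\ne p$, let $M_\ell(Y)$ be the Zariski closure of the image of the arithmetic fundamental group acting on the rational Tate module $V_\ell$. Let $V_p$ be the dual of the overconvergent $F$-isocrystal given by the first cohomology of $A$, and let $M_p(Y)$ be its arithmetic monodromy group [DA20]. With base point $z$, each of these groups contains $\pi_z$. We use three standard facts.

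* **(M1)** The eigenvalues of $\pi_z$ are congruent to $1$ modulo $n$, so they generate a torsion-free group. Hence $\pi_z$ generates a Zariski dense subgroup of a torus, and $M_\ell(Y)$ is connected by Chebotarev's theorem (see [DA20, §4] for $\ell=p$). In particular, for $\ell\neq p$ the group is unchanged when we enlarge the finite field or pull back along a dominant morphism.
* **(M2)** The group $M_\ell(Y)$ is reductive, and its derived group is the neutral component of the geometric monodromy group. This follows from purity ([De, 1.3.9, 3.4.1], [DA20, §3]) and the semisimplicity of $\pi_z$.
* **(M3)** For a finite set $S$ of primes different from $p$, the image of the geometric fundamental group contains an open subgroup of $\prod_{\ell\in S}M_\ell(Y)^{\mathrm{der}}(\mathbb Q_\ell)$. For one prime see [vH, §3.1]. The general case follows because the $\ell$-adic image is virtually pro-$\ell$.

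The next statement is a form of results of Chin [Chi] and D'Addezio [DA20].

**Proposition 2.1.2.** *There are a connected reductive group $\mathsf M\subset \mathrm{GL}_{2g}$ over $\overline{\mathbb Q}$, a maximal torus $\mathsf T\subset\mathsf M$, and elements $t_z\in\mathsf T(\overline{\mathbb Q})$ for $z\in Y(k)$, with the following property. For every prime $\ell$, including $p$, and every embedding $\lambda:\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$, there is an isomorphism*
$$\iota_\lambda:\mathsf M\otimes_\lambda\overline{\mathbb Q}_\ell\longrightarrow M_\ell(Y)_{\overline{\mathbb Q}_\ell}$$
*that matches the $2g$-dimensional representations and takes every $t_z$ to a conjugate of $\pi_z$.*

*Proof.* Fix $\lambda_0$ above a prime $\ell_0\ne p$. Descend $M_{\ell_0}(Y)$ and its representation to $\overline{\mathbb Q}$, and conjugate each $\pi_z$ into a maximal torus. This defines $\mathsf M$, $\mathsf T$ and $t_z$.

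Every irreducible constituent of a tensor construction on $V_\ell\otimes\overline{\mathbb Q}_\ell$ has an irreducible $\ell_0$-adic companion, that is, a lisse sheaf with the same Frobenius traces in $\overline{\mathbb Q}$ ([La], [Dr], [AE]; see [DA20, §3]). Semisimple objects are determined by these traces, and $V_{\ell_0}$ is the companion of $V_\ell$. So companions give an isomorphism between the Grothendieck semirings of representations of $M_\ell(Y)_{\overline{\mathbb Q}_\ell}$ and of $\mathsf M$. By [KLV], every such isomorphism for connected reductive groups comes from an isomorphism $\iota_\lambda$ of groups. The semisimple elements $\iota_\lambda(t_z)$ and $\pi_z$ have equal traces in all representations, so they are conjugate. ∎

Write $X$ for the character group of $\mathsf T$, $\Phi\subset X$ for the set of roots, and $W$ for the Weyl group. An irreducible component $\Psi\subset\Phi$ defines a simple ideal $\mathfrak m_\Psi\subset\operatorname{Lie}\mathsf M$. When working at one point $z$, we modify $\iota_\lambda$ by an inner automorphism so that $\iota_\lambda(t_z)=\pi_z$. This does not affect $\iota_\lambda(\mathfrak m_\Psi)$. Varying $\lambda$ shows that the characteristic polynomial of $\pi_z$ on $\operatorname{Lie}M_\ell(Y)$ has rational coefficients and is independent of $\ell$.

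### 2.2. Regular points and slopes

Let $T_z$ be the Zariski closure of $\pi_z^{\mathbb Z}$ in the $\mathbb Q$-torus $\mathbb Q[\pi_z]^\times$. We call $z$ *regular* if $\dim T_z=\dim\mathsf T$. In that case $\pi_z\mapsto t_z$ identifies $T_{z,\overline{\mathbb Q}}$ with $\mathsf T$. Then $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ acts on $X$, and $T_z(\mathbb Q)$ acts on each $V_\ell$ through $\iota_\lambda$. Part (1) of the next lemma is due to Serre.

**Lemma 2.2.1.** *(1) The regular points are Zariski dense in $Y$.*

*(2) Let $\Sigma$ be a finite set of primes different from $p$, and let $T_\ell\subset M_\ell(Y)$ be a maximal torus for each $\ell\in\Sigma$. There is a regular point $z$ such that $\pi_z$ is $M_\ell(Y)(\mathbb Q_\ell)$-conjugate into $T_\ell$ for all $\ell\in\Sigma$, and such that the image of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ in $\operatorname{Aut}X$ contains $W$.*

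*Proof.* We may assume $\dim Y>0$. For $\chi\in X$, the number $\chi(t_z)$ is a unit away from $p$, and all its archimedean absolute values agree. By Kronecker's theorem and (M1),
$$\chi(t_z)=1\iff \chi(t_z)\text{ is a unit at every place above }p.\tag{2.2.a}$$
For a $p$-adic valuation with $\operatorname{ord}(q_z)=1$, the functional $\chi\mapsto\operatorname{ord}\chi(t_z)$ sends the weights of the $2g$-dimensional representation to slopes of $A_z$. Only finitely many functionals can occur. Hence only finitely many subtori of $\mathsf T$ occur as the closure of $t_z^{\mathbb Z}$. So there is a dense open conjugation-invariant subset $\mathsf M'\subset\mathsf M$ such that $z$ is regular whenever $t_z\in\mathsf M'$. Chebotarev's theorem, applied to each dense open subset of $Y$, gives (1).

The group $M_\ell(Y)$ is split whenever a fixed regular $T_z$ splits over $\mathbb Q_\ell$. For each $w\in W$ choose such a prime $\ell_w\notin\Sigma\cup\{p\}$, all distinct, and an unramified maximal torus $T_{\ell_w}\subset M_{\ell_w}(Y)$ of type $w$. For $\ell\in\Sigma\cup\{\ell_w\}_w$, the conjugates of regular elements of $T_\ell(\mathbb Q_\ell)$ form an open set, which meets every open subgroup of $M_\ell(Y)^{\mathrm{der}}(\mathbb Q_\ell)$.

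By (M3) these conditions define a nonempty open subset of the arithmetic fundamental group. Its image in each $M_\ell(Y)$ is Zariski dense, so it contains the Frobenius of a regular point $z$. The Frobenius of $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ at a place above $\ell_w$ then acts on $X$ by a $W$-conjugate of $w$. A subgroup of $W$ that meets every conjugacy class is all of $W$, which gives (2). ∎

**For the rest of §2.2 and in §2.3, assume that $Y$ maps into a central leaf $C$.**

**Lemma 2.2.2.** *Let $\Psi\subset\Phi$ be an irreducible component. For every $p$-adic valuation of $\overline{\mathbb Q}$, the multiset $\{\operatorname{ord}\rho(t_z)/\operatorname{ord}q_z\}_{\rho\in\Psi}$ is independent of $z$. Moreover, no $t_z$ acts trivially on $\mathfrak m_\Psi$.*

*Proof.* For $\lambda$ above $p$, the ideal $\iota_\lambda(\mathfrak m_\Psi)$ defines a direct summand of the $F$-isocrystal $\operatorname{End}(V_p)\otimes\overline{\mathbb Q}_p$. The latter has constant Newton polygon. By semicontinuity [Ka], applied to the summand and a complement, so does the summand. This is the first claim.

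If some $t_z$ acted trivially on $\mathfrak m_\Psi$, the first claim and (2.2.a) would give $\rho(t_{z'})=1$ for all $\rho\in\Psi$ and all $z'$. This is false when $z'$ is regular. ∎

Fix one $p$-adic valuation. For a union $\Phi'$ of components of $\Phi$, put
$$\delta(\Phi')=\sum_{\rho\in\Phi'}\max\Bigl(0,\frac{\operatorname{ord}\rho(t_z)}{\operatorname{ord}q_z}\Bigr),\qquad \delta(Y)=\delta(\Phi).$$
The number $\delta(Y)$ is unchanged by dominant pullback, and by replacing $A$ with an isogenous abelian scheme. For a singular variety we define it using the smooth locus.

### 2.3. Tate-linearity

**2.3.1.** Let $z\in C(k)$ and $\mathbb X=A_z[p^\infty]$, and let $\mathbb D$ be the rational covariant Dieudonné module of $\mathbb X$. Let $\mathfrak b$ be a Frobenius-stable Lie subalgebra of the negative slope part of $\operatorname{End}\mathbb D$. It integrates to a unipotent formal group of self-quasi-isogenies of $\mathbb X$. The quotient of this group by its subgroup of automorphisms is a formally smooth closed formal subscheme $\mathrm{TL}(\mathfrak b)$ of the deformation space of $\mathbb X$. Its dimension is minus the sum of the slopes of $\mathfrak b$. These are the *Tate-linear* formal subvarieties ([CO], [DvH], [Gr, §2]).

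An automorphism $\alpha$ of $\mathbb X$ acts on them by conjugation. In particular, if $\alpha$ centralises $\mathfrak b$, then it acts trivially on $\mathrm{TL}(\mathfrak b)$, and so it lifts to the deformation over $\mathrm{TL}(\mathfrak b)$.

We use the following three results.

* **(T1)** ([DA23, Thm. 1.1.1], [DvH, Thm. II].) The monodromy group of the isocrystal $V_p$ restricted to $Y^{/z}$ is the unipotent radical of the parabolic subgroup of $M_p(Y)^{\mathrm{der}}$ defined by the slope filtration. Its Lie algebra $\mathfrak u_z$ is therefore the negative slope part of $\operatorname{Lie}M_p(Y)$.
* **(T2)** ([DvH, Thm. 6.1.1], [Gr, Thm. 1.1].) A smooth formal subvariety $S\subset C^{/z}$ is contained in $\mathrm{TL}(\mathfrak b)$ if and only if the monodromy group of $V_p$ over $S$ has Lie algebra contained in $\mathfrak b$.
* **(T3)** (Orbital rigidity [CO]; see also [DvH, §7].) Suppose that $\alpha\in\operatorname{Aut}\mathbb X$ normalises $\mathfrak b$, and that none of its eigenvalues on $\mathfrak b$ is a root of unity. Then every reduced irreducible $\alpha$-stable closed formal subscheme of $\mathrm{TL}(\mathfrak b)$ is Tate-linear.

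In the language of [CO], the hypothesis of (T3) says that the closure of $\alpha^{\mathbb Z}$ acts strongly nontrivially.

**Proposition 2.3.2.** *Suppose that $Y\to C$ is unramified. Then $Y^{/z}\subset\mathrm{TL}(\mathfrak u_z)$ for every $z$, and $\dim Y\le\delta(Y)$. If $Y^{/z}$ is Tate-linear for one $z$, then $\dim Y=\delta(Y)$. Conversely, if $\dim Y=\delta(Y)$, then $Y^{/z}$ is Tate-linear for all $z$.*

*Proof.* The inclusion follows from (T1) and (T2). Proposition 2.1.2 gives $\dim\mathrm{TL}(\mathfrak u_z)=\delta(Y)$, which proves the inequality and the converse. If $Y^{/z}=\mathrm{TL}(\mathfrak b)$, then $\mathfrak u_z\subset\mathfrak b$ by (T2), so $\dim Y\ge\delta(Y)$. ∎

When $\dim Y=\delta(Y)$ we call $Y$ Tate-linear. The closure of its image is then Tate-linear in the sense of §1.1.

### 2.4. Two finiteness statements

**2.4.1.** For each $c$, the endomorphisms $\beta$ of fibres of $A$ with $\operatorname{tr}(\beta\beta^\dagger)=c$ are parametrised by a finite unramified $\mathcal A$-scheme $\mathcal E_c$. Here $\dagger$ is the Rosati involution. The pullback of $\mathcal E_c$ to $Y$ is finite étale over a dense open subset. At a point of that subset, every such $\beta$ therefore commutes with $M_\ell(Y)^{\mathrm{der}}$ for $\ell\neq p$.

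Now fix an embedding of the minimal compactification of $\mathcal A$ in $\mathbb P^r$, given by sections of a power $\omega^m$ of the Hodge bundle. The following is Zarhin's height argument [Za].

**Lemma 2.4.2.** *Let $F$ be a smooth connected variety over a perfect field $\kappa\supset\mathbb F_p$, and let $\phi:F\to\mathcal A$ be a morphism. There is a finite-dimensional subspace $L\subset H^0(F,\phi^*\omega^m)$ with the following property. If $\phi':F\to\mathcal A$ is such that $\phi'^*A$ is prime-to-$p$ isogenous to $\phi^*A$, then the resulting map $F\to\mathbb P^r$ is given by a nowhere vanishing element of $L^{r+1}$. In particular, if $\kappa$ is finite, there are only finitely many such $\phi'$.*

*Proof.* Choose a normal projective compactification $\overline F$. Because of the level structure, $\phi^*A$ has semistable reduction at every prime divisor of $\overline F$. Let $L$ consist of the sections that are integral for the Néron model at each of these divisors. It is the space of sections of a reflexive sheaf on $\overline F$, so it is finite-dimensional.

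A prime-to-$p$ isogeny identifies the Hodge bundles of the two abelian schemes, and also those of their Néron models. Modular forms take integral values on semi-abelian schemes [FC, V.2]. Hence the coordinates of $\phi'$ lie in $L$. ∎

## 3. Orbit closures of Hecke pairs

In §3.1 we define Hecke pairs and show that their orbit closures are again Hecke pairs. In §3.2 we treat the orbits of regular points, and in §3.3 we pass to all points.

From now on $\Sigma$ is a nonempty finite set of primes different from $p$. Put $G_\Sigma=\prod_{\ell\in\Sigma}\mathrm{GSp}_{2g}(\mathbb Q_\ell)$, and let $U_\Sigma\subset G_\Sigma$ be the principal congruence subgroup of level $n$. Let $\mathrm{pr}:\mathcal A_\Sigma\to\mathcal A$ be the pro-étale $U_\Sigma$-torsor of infinite level at $\Sigma$. It carries a right action of $G_\Sigma$ defined over $\mathbb F_p$.

A connected component $\tilde Y$ of $Y\times_{\mathcal A}\mathcal A_\Sigma$ is a torsor over $Y$ under the image $\Gamma\subset U_\Sigma$ of the geometric fundamental group. The choice of $\tilde Y$ realises $M_\ell(Y)$ as a subgroup of $\mathrm{GSp}_{2g,\mathbb Q_\ell}$ for $\ell\in\Sigma$.

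### 3.1. Hecke pairs

Let $H$ be an isotropic almost $\mathbb Q_\ell$-simple group, and let $H(\mathbb Q_\ell)^+$ be the subgroup generated by unipotent elements. It is open and of finite index in $H(\mathbb Q_\ell)$ [BT, §6]. By a theorem of Tits, its proper open subgroups are compact [Pr].

**Lemma 3.1.1.** *Let $H$ be almost $\mathbb Q_\ell$-simple, and let $U\subset H(\mathbb Q_\ell)$ be an open subgroup. Suppose that $U$ is stable under a group of automorphisms of $H$ that is unbounded in $\mathrm{GL}(\operatorname{Lie}H)$. Then $H$ is isotropic and $U\supset H(\mathbb Q_\ell)^+$.*

*Proof.* An anisotropic group has a compact automorphism group, so $H$ is isotropic. If $U\cap H(\mathbb Q_\ell)^+$ were compact, the logarithms of its elements would span a lattice stable under the given automorphisms. So it is not compact, and Tits's theorem applies. ∎

Suppose given connected reductive subgroups $M_\ell\subset\mathrm{GSp}_{2g,\mathbb Q_\ell}$ for $\ell\in\Sigma$. We call $N\subset G_\Sigma$ *standard* if it is generated by groups $H(\mathbb Q_\ell)^+$, where $H$ runs through a set of isotropic almost $\mathbb Q_\ell$-simple normal subgroups of the $M_\ell$. These $H$ are the *factors* of $N$. We write $\mathfrak n_\ell$ for the sum of the Lie algebras of the factors at $\ell$.

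**Definition 3.1.2.** A *Hecke pair* $(Y,N)$ consists of:

* a smooth connected $k$-variety $Y$, unramified over a central leaf, with a component $\tilde Y$ as above;
* a standard subgroup $N$ for the groups $M_\ell(Y)$;
* an action of $\Pi=N\Gamma$ on $\tilde Y$ that extends the action of $\Gamma$ and makes $\tilde Y\to\mathcal A_\Sigma$ equivariant.

The group $\Gamma$ normalises $N$, and it is open in $\Pi$ by (M3). So each element of $\Pi$ defines a finite étale correspondence on $Y$. The *orbit* $O(y)$ of a geometric point $y$ is the image in $Y$ of $\tilde yN$, for any lift $\tilde y$ to $\tilde Y$. As in [vH, §3.1], the closure of an orbit and the smooth locus of that closure are stable under these correspondences. For $y\in Y(k)$, write $Z_y$ for the smooth locus of $\overline{O(y)}$.

The next proof adapts an argument of [C05] and [vH, §3.1].

**Lemma 3.1.3.** *For $y\in Y(k)$, the variety $Z_y$ is connected and contains $O(y)$, and $(Z_y,N)$ is a Hecke pair.*

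*Proof.* Let $Z$ be a connected component of $Z_y$. Let $\tilde Z\subset\tilde Y$ be a connected component of its preimage, with stabiliser $P\subset\Pi$. The group $\Gamma$ has finitely many orbits on the components of the preimage of $Z_y$. So $\Pi=P\cdot Q$ for a compact set $Q$.

An element of $P$ gives a finite étale correspondence on $Z$ and a quasi-isogeny between the two pullbacks of $A$, all defined over a finite field. By (M1) it therefore normalises $M_\ell(Z)$.

The trace form is nondegenerate on $\operatorname{Lie}M_\ell(Z)$. Let $e$ be the orthogonal projection of $\mathfrak{gl}_{2g}$ onto this subspace. It is fixed by $P$, so its $\Pi$-orbit is bounded. A bounded polynomial is constant, so every one-parameter unipotent subgroup of $N$ fixes $e$. Hence each factor $H$ of $N$ normalises $M_\ell(Z)$.

The commutator group $[H,M_\ell(Z)]$ is thus a connected normal subgroup of $H$ contained in $M_\ell(Z)$. It is nontrivial by Lemma 2.2.2, so $H\subset M_\ell(Z)$. By (M3), $P\cap H(\mathbb Q_\ell)$ is open in $H(\mathbb Q_\ell)$. Since $\Pi=PQ$, the action of $P$ on $\operatorname{Lie}H$ is unbounded. Lemma 3.1.1 gives $N\subset P$.

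Thus $(Z,N)$ is a Hecke pair and $Z$ is a union of orbits. As $Z$ meets $O(y)$, it contains $O(y)$, and so $Z=Z_y$. ∎

**3.1.4.** Consider the pairs $(\lambda,\mathfrak h)$, where $\lambda$ lies above some $\ell\in\Sigma$ and $\mathfrak h$ is a simple ideal of $\mathfrak n_\ell\otimes\overline{\mathbb Q}_\ell$. Each such pair determines a component $\Psi\subset\Phi$ by $\iota_\lambda(\mathfrak m_\Psi)=\mathfrak h$. Let $\Phi_N$ be the union of these components, and put
$$\delta(N)=\delta(\Phi_N),\qquad \mathfrak a=\bigoplus_{\Psi\subset\Phi_N}\mathfrak m_\Psi,\qquad \mathfrak a'=\bigoplus_{\Psi\not\subset\Phi_N}\mathfrak m_\Psi .$$
For every $\lambda$ above $\ell\in\Sigma$, the ideal $\iota_\lambda(\mathfrak a)$ contains $\mathfrak n_\ell$, and $\iota_\lambda(\mathfrak a')$ commutes with $N$.

If $z$ is regular, a root $\rho$ lies in $\Phi_N$ exactly when $\lambda(\rho(t_z))$ is an eigenvalue of $\pi_z$ on $\mathfrak n_\ell$ for some such $\lambda$. So $\Phi_N$ is stable under the Galois action on $X$ attached to $z$.

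**Lemma 3.1.5.** *The numbers $\dim\mathfrak a$ and $\delta(N)$ are the same for $(Y,N)$ and for $(Z_y,N)$.*

*Proof.* Attach to $(\lambda,\mathfrak h)$ the function $z\mapsto\lambda^{-1}\operatorname{tr}(\pi_z\mid\mathfrak h)$. By Chebotarev's theorem, two pairs determine the same component for $Y$ exactly when their functions agree on $Y$. The same holds for $Z_y$. It therefore suffices to show that functions which differ on $Y$ also differ on $Z_y$.

Suppose that $(\lambda,\mathfrak h)$ determines $\Psi$ and that a second pair determines $\Psi'\ne\Psi$. The Lie algebra of $M_\ell(Z_y)_{\overline{\mathbb Q}_\ell}$ contains $\mathfrak h$, which acts nontrivially on itself and trivially on $\iota_\lambda(\mathfrak m_{\Psi'})$. These two representations of the reductive group $M_\ell(Z_y)$ are thus not isomorphic, so their Frobenius traces differ. ∎

### 3.2. Orbits of regular points

**Lemma 3.2.1.** *There are a regular point $z\in Y(k)$ and an element $\alpha\in T_z(\mathbb Q)$ such that:*

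1. *$\alpha$ induces an automorphism of $A_z[p^\infty]$ that preserves $Y^{/z}$;*
2. *$\rho(\alpha)$ is not a root of unity for $\rho\in\Phi_N$;*
3. *$\rho(\alpha)=1$ for $\rho\in\Phi\setminus\Phi_N$.*

*Proof.* Apply Lemma 2.2.1(2), taking each $T_\ell$ to contain a maximal split torus. Lift the resulting point $z$ to $\tilde z\in\tilde Y(k)$, and regard $\pi_z$ as an element of $U_\Sigma$. Each factor $H$ of $N$ has a nontrivial $\mathbb Q_\ell$-rational cocharacter $\mu_H$ that factors through $T_{z,\mathbb Q_\ell}$. Let $t$ be a positive power of $\prod_H\mu_H(\ell)$ lying in $N$.

Since $t$ commutes with $\pi_z$, the images in $\mathcal A$ of the points $\tilde zt^j$ are all defined over $\mathbb F_{q_z}$. Their images in $Y$ are therefore finite in number. So $\tilde zt^i=\tilde zt^j\gamma$ for some $i\neq j$ and $\gamma\in\Gamma$. Comparing the Frobenius elements of the two sides shows that $\gamma$ commutes with $\pi_z$. Hence $\gamma\in\prod_{\ell\in\Sigma}T_z(\mathbb Q_\ell)$, and $\alpha=t^{j-i}\gamma$ fixes $\tilde z$.

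By the moduli description of $\mathcal A_\Sigma$, the element $\alpha$ comes from a self-quasi-isogeny of $A_z$. This quasi-isogeny preserves the polarisation up to a scalar and is a unit at all primes outside $\Sigma$. It lies in $\operatorname{End}^0(A_z)\cap T_z(\mathbb Q_\ell)=T_z(\mathbb Q)$. The Hecke action of $\alpha$ on $\mathcal A^{/z}$ agrees with its action through $A_z[p^\infty]$; this is the local stabiliser principle, see [vH, §6.1]. As $\alpha$ acts on $\tilde Y$, we get (1).

Let $\rho\in\Phi\setminus\Phi_N$. Then $\rho(\alpha)$ is a unit above $\Sigma$, because $t$ centralises every $\iota_\lambda(\mathfrak a')$ and $\gamma$ lies in a compact group. It is also a unit at all other finite places, and its archimedean absolute values are $1$. So it is a root of unity. Replacing $\alpha$ by a power gives (3).

Finally, let $X'\subset X$ consist of the characters $\chi$ for which $\chi(\alpha)$ is a root of unity. This subgroup is saturated and Galois-stable, hence $W$-stable. If it contains one root of a component $\Psi$, it therefore contains all of $\Psi$. Now let $\Psi\subset\Phi_N$, and choose $\lambda$ so that $\iota_\lambda(\mathfrak m_\Psi)$ is a geometric factor of the Lie algebra of some $H$. Being $\mathbb Q_\ell$-rational, $\mu_H$ is nontrivial in every geometric factor of $H$. So $\lambda(\rho(\alpha))$ is a non-unit for some $\rho\in\Psi$. This proves (2). ∎

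**Corollary 3.2.2.** *If $\Phi_N=\Phi$, then $Y$ is Tate-linear of dimension $\delta(N)$.*

*Proof.* Take $z$ and $\alpha$ as in the lemma. The element $\alpha$ lies in $M_p(Y)$ and commutes with Frobenius, so it normalises $\mathfrak u_z$. Its eigenvalues there are among the $\rho(\alpha)$ with $\rho\in\Phi$. Apply (T3) to $Y^{/z}\subset\mathrm{TL}(\mathfrak u_z)$, and then use Proposition 2.3.2. ∎

**Proposition 3.2.3.** *Let $z\in Y(k)$ be regular. Then $\operatorname{Lie}M_\ell(Z_z)^{\mathrm{der}}\otimes\overline{\mathbb Q}_\ell=\iota_\lambda(\mathfrak a)$ for $\lambda$ above $\ell\in\Sigma$, and $Z_z$ is Tate-linear of dimension $\delta(N)$.*

*Proof.* Since $\Phi_N$ is Galois-stable, the neutral component of $\bigcap_{\rho\in\Phi_N}\ker\rho$ is a subtorus of $T_z$ defined over $\mathbb Q$. No root outside $\Phi_N$ is trivial on it. Choose a rational point $\beta$ of this subtorus with $\rho(\beta)\ne1$ for all $\rho\in\Phi\setminus\Phi_N$, and multiply it by an integer to make it an endomorphism of $A_z$. Then $\beta$ commutes with $N$, and its centraliser in $\operatorname{Lie}M_\ell(Y)\otimes\overline{\mathbb Q}_\ell$ has derived algebra $\iota_\lambda(\mathfrak a)$.

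For $\nu\in N$, the abelian variety at $\tilde z\nu$ is obtained from $A_z$ by applying $\nu$ to the Tate lattices at $\Sigma$. The polarisation is unchanged because $\nu$ is symplectic. As $\beta$ commutes with $\nu$, it is an endomorphism of this abelian variety too. It has the same matrix in the frame $\tilde z\nu$, and the same value of $\operatorname{tr}(\beta\beta^\dagger)$.

The orbit is dense in $Z_z$, so §2.4.1 shows that $\beta$ commutes with $M_\ell(Z_z)^{\mathrm{der}}$. The Lie algebra of this group therefore lies in $\iota_\lambda(\mathfrak a)$. By Lemma 3.1.5 equality holds, and the pair $(Z_z,N)$ satisfies the hypothesis of Corollary 3.2.2. ∎

**Corollary 3.2.4.** *For every $y\in Y(k)$ we have $\dim Z_y\ge\delta(N)$. If equality holds, then $Z_y$ is Tate-linear.*

*Proof.* Apply Proposition 3.2.3 to a regular point of the pair $(Z_y,N)$, and use Lemma 3.1.5. ∎

### 3.3. Proof of Theorem II

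Write $\delta=\delta(N)$. By Lemma 3.1.3 and Corollary 3.2.4, it remains to show that the orbit closure of every geometric point has dimension at most $\delta$. We may assume that $\dim Y>\delta$.

**Lemma 3.3.1.** *There is a smooth connected variety $F$ with a quasi-finite morphism to $Y$ such that:*

1. *$\dim F\ge\dim Y-\delta$;*
2. *the points of $F$ that map to regular points of $Y$ are dense;*
3. *$\operatorname{Lie}M_\ell(F)^{\mathrm{der}}\subset\iota_\lambda(\mathfrak a')$ for $\lambda$ above $\ell\in\Sigma$, and the image $\Gamma_F\subset\Gamma$ of the geometric fundamental group of $F$ commutes with $N$.*

*Proof.* Take $z$ and $\alpha$ as in Lemma 3.2.1, and let $\mathfrak u_z^\alpha$ be the centraliser of $\alpha$ in $\mathfrak u_z$. By parts (2) and (3) of that lemma, $\mathrm{TL}(\mathfrak u_z^\alpha)$ has codimension $\delta$ in $\mathrm{TL}(\mathfrak u_z)$. Both are formally smooth, so the first is cut out of the second by $\delta$ equations. Since $Y^{/z}\subset\mathrm{TL}(\mathfrak u_z)$, Krull's theorem gives
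$$\dim\bigl(Y^{/z}\cap\mathrm{TL}(\mathfrak u_z^\alpha)\bigr)\ge\dim Y-\delta .$$

Let $\beta$ be a prime-to-$p$ integer multiple of $\alpha$ that is an endomorphism of $A_z$. By §2.3.1 and the Serre–Tate theorem, $\beta$ lifts over this intersection. So $\mathcal E_c\times_{\mathcal A}Y$, for the appropriate $c$, has an irreducible component through $(z,\beta)$ of dimension at least $\dim Y-\delta$. Let $F$ be the smooth locus of its normalisation.

The fundamental group of $F$ surjects onto that of the normalisation. So $M_\ell(F)$ contains $T_{z,\mathbb Q_\ell}$ and has the same rank as $M_\ell(Y)$. Regular points of $F$ therefore map to regular points of $Y$, which gives (2).

The group $M_\ell(F)$ commutes with $\alpha$, which gives the inclusion in (3). After passing to a finite étale cover of $F$, we have $\Gamma_F\subset\prod_{\ell\in\Sigma} M_\ell(F)^{\mathrm{der}}(\mathbb Q_\ell)$, and this group commutes with $N$. ∎

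**3.3.2.** Let $\tilde F\to\tilde Y$ be the corresponding $\Gamma_F$-torsor over $F$. For $\nu\in N$, the composite $\tilde F\to\tilde Y\xrightarrow{\nu}\tilde Y\to Y$ is $\Gamma_F$-invariant by Lemma 3.3.1(3). It therefore descends to a morphism
$$\phi_\nu:F\to Y,$$
and $\phi_\nu^*A$ is prime-to-$p$ isogenous to $\phi_1^*A$. For a geometric point $f$ of $F$, the points $\phi_\nu(f)$ make up the orbit of $\phi_1(f)$, which we denote by $O(f)$.

Let $I\subset F\times Y$ be the closure of the union of the graphs of the $\phi_\nu$. If $\eta$ is a geometric generic point of $F$, then $I_\eta=\overline{O(\eta)}$.

**Lemma 3.3.3.** *We have $\dim I_\eta\le\delta$.*

*Proof.* By Lemma 2.4.2, each composite $F\xrightarrow{\phi_\nu}Y\to\mathbb P^r$ is given by a nowhere vanishing $s_\nu\in L^{r+1}$. Let $S$ be the Zariski closure of $\{s_\nu\}$ in the affine space $L^{r+1}$. Consider the constructible set
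$$J=\{(f,[s(f)]) : f\in F,\ s\in S,\ s(f)\neq 0\}\subset F\times\mathbb P^r .$$
For $f\in F(k)$, the $s_\nu$ are dense in $\{s\in S:s(f)\ne0\}$. So the fibre $J_f$ lies in the closure of the image of $O(f)$.

By Lemma 3.3.1(2) and Proposition 3.2.3, we get $\dim J_f\le\delta$ for a dense set of points $f$. By constructibility, $\dim J_\eta\le\delta$. The image of $O(\eta)$ lies in $J_\eta$, and $Y\to\mathbb P^r$ is quasi-finite. The lemma follows. ∎

**Lemma 3.3.4.** *The variety $I$ is irreducible and dominates $Y$.*

*Proof.* Let $I_1,\dots,I_e$ be the irreducible components of $I$. The graphs contained in $I_j$ are dense in it. So the generic fibre of $I_j\to F$ has a dense set of rational points, and it is geometrically irreducible. Choose $\nu_j$ such that the graph of $\phi_{\nu_j}$ lies in $I_j$ and in no other component.

Shrink $F$ so that this graph is disjoint from the other components, and so that all fibres of each $I_j\to F$ are irreducible of dimension at most $\delta$. For $f\in F(k)$, the variety $\overline{O(f)}\subset I_f$ is irreducible by Lemma 3.1.3, and it contains every $\phi_{\nu_j}(f)$. Hence $e=1$. Corollary 3.2.4 then shows that $I_f=\overline{O(f)}$ and that this has dimension $\delta$. Thus
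$$\dim I=\dim F+\delta\ge\dim Y .$$

It now suffices to find a nonempty finite fibre of $I\to Y$. Take a regular point $y\in\phi_1(F(k))$. If $(f,y)\in I(k)$, then $\overline{O(y)}\subset\overline{O(f)}$. These are equal by dimension, so $\phi_1(f)\in Z_y$.

If the fibre over $y$ were infinite, then $\phi_1(F)\cap Z_y$ would contain a smooth curve $B$. By Proposition 3.2.3 and Lemma 3.3.1(3),
$$\operatorname{Lie}M_\ell(B)^{\mathrm{der}}\subset\iota_\lambda(\mathfrak a)\cap\iota_\lambda(\mathfrak a')=0 .$$
So $\delta(B)=0<\dim B$, contradicting Proposition 2.3.2. ∎

*Proof of Theorem II.* By Lemma 3.3.4, a geometric generic point of $I$ is a pair $(\eta,\xi)$ of geometric generic points of $F$ and $Y$, with $\xi\in\overline{O(\eta)}$. So $\dim\overline{O(\xi)}\le\delta$ by Lemma 3.3.3. The same bound then holds for every geometric point above the generic point of $Y$.

Let $y\in Y(\Omega)$. Choose a valuation ring $R\supset\Omega$ with algebraically closed fraction field and residue field $\Omega$, and an $R$-point of $Y$ that specialises the generic point to $y$. The correspondences are finite étale, so the orbit of the generic point consists of $R$-points and reduces onto $O(y)$. The closure in $Y_R$ of a subvariety of the generic fibre of dimension at most $\delta$ has special fibre of dimension at most $\delta$. Hence $\dim\overline{O(y)}\le\delta$. ∎

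## 4. From subsets of Hecke orbits to orbits of groups

In this section we show that an irreducible variety containing a dense subset of a $\Sigma$-Hecke orbit is the closure of an orbit of a standard subgroup. We state the result in §4.1 and prove it in §4.2.

### 4.1. Statement

Let $K$ be a finitely generated field of characteristic $p$ with algebraic closure $\Omega$, and put $\mathrm{Gal}_K=\operatorname{Aut}(\Omega/K)$. Let $x\in\mathcal A(K)$. Let $Z\subset\mathcal A_K$ be a geometrically integral closed subvariety, with smooth locus $Z^\circ$.

Fix an irreducible component $\tilde Z$ of $\mathrm{pr}^{-1}(Z_\Omega)$, and let $P\subset G_\Sigma$ be its stabiliser. Then $\Gamma=P\cap U_\Sigma$ is the image of $\pi_1(Z^\circ_\Omega)$. By passing to the normalisation of $Z$, one sees that each fibre of $\tilde Z(\Omega)\to Z(\Omega)$ is a finite union of $\Gamma$-orbits.

Let $M_\ell$ be the Zariski closure of the image of $\pi_1(Z^\circ)$. Spreading out over a finite field shows that it is connected and reductive. The neutral component $M_\ell^{\mathrm{geo}}$ of the Zariski closure of the image of $\Gamma$ is normal in $M_\ell^{\mathrm{der}}$. As in (M3), $\Gamma$ contains an open subgroup of $\prod_{\ell\in\Sigma} M_\ell^{\mathrm{geo}}(\mathbb Q_\ell)$.

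Let $N$ be the largest standard subgroup for the groups $M_\ell^{\mathrm{geo}}$ that is contained in $P$. It is also standard for the $M_\ell$.

**Proposition 4.1.1.** *Suppose that the points of the $\Sigma$-Hecke orbit of $x$ are dense in $Z_\Omega$. Then $\mathrm{pr}(\tilde yN)$ is dense in $Z_\Omega$ for some $\tilde y\in\tilde Z(\Omega)$.*

### 4.2. Proof of Proposition 4.1.1

We may assume $\dim Z>0$. As $\Omega$ is countable, there is a sequence $x_i\in Z^\circ(\Omega)$ in the orbit of which every infinite subsequence is dense. Lift $x$ to a point $\tilde x$ of $\mathcal A_\Sigma$, and lift $x_i$ to $\tilde x_i=\tilde xg_i\in\tilde Z(\Omega)$ with $g_i\in G_\Sigma$. Since $\tilde Z\to Z_\Omega$ is integral, every infinite subsequence of the $\tilde x_i$ is dense in $\tilde Z$.

**4.2.1.** Define $\theta:\mathrm{Gal}_K\to U_\Sigma$ by $\sigma\tilde x=\tilde x\theta(\sigma)$, and put $\theta_i=g_i^{-1}\theta g_i$. Then $\sigma\tilde x_i=\tilde x_i\theta_i(\sigma)$. An open subgroup of the image of $\theta$ is a product of $\ell$-adic Lie groups, with Lie algebras $\mathfrak g_\ell$.

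Decompose $\operatorname{Lie}M_\ell$ into ideals as
$$\operatorname{Lie}M_\ell=\mathfrak c_\ell\oplus\mathfrak n_\ell\oplus\mathfrak n'_\ell,\qquad\text{where }\operatorname{Lie}M_\ell^{\mathrm{geo}}=\mathfrak n_\ell\oplus\mathfrak n_\ell' .$$
For $\sigma$ in an open subgroup depending on $i$, the element $\theta_i(\sigma)$ lies in the image of $\pi_1(Z^\circ)$ and satisfies $\sigma\tilde Z=\tilde Z\theta_i(\sigma)$. Hence $\operatorname{Ad}(g_i^{-1})$ maps $\mathfrak g_\ell$ into $\operatorname{Lie}M_\ell$, and the $\mathfrak c_\ell$-component of this map is independent of $i$.

These maps $\mathfrak g_\ell\to\operatorname{Lie}M_\ell$ are all conjugate under $\mathrm{GL}_{2g}$. Since $\operatorname{Lie}M_\ell$ has an $M_\ell$-stable complement in $\mathfrak{gl}_{2g}$, Richardson's tangent space argument [Ri] shows that they lie in finitely many $M_\ell(\overline{\mathbb Q}_\ell)$-orbits. By [BS] they lie in finitely many orbits of $M_\ell(\mathbb Q_\ell)$, and so of any subgroup of finite index.

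After passing to a subsequence, we may therefore find $\nu_i\in N$ such that, for all $\ell\in\Sigma$ and $v\in\mathfrak g_\ell$,
$$\operatorname{Ad}(g_i^{-1})v=v^{c}+\operatorname{Ad}(\nu_i)v^{N}+v_i'.\tag{4.2.a}$$
Here $v^c\in\mathfrak c_\ell$ and $v^N\in\mathfrak n_\ell$ do not depend on $i$, and the $v_i'\in\mathfrak n'_\ell$ are conjugate to one another.

**Lemma 4.2.2.** *For every $v\in\mathfrak g_\ell$, the sequence $v_i'$ is bounded.*

*Proof.* Suppose not. After scaling $v$, we can find a continuous homomorphism $s\mapsto\sigma_s$ from $\mathbb Z_\ell$ to $\mathrm{Gal}_K$ with $\theta(\sigma_s)=\exp(sv)$. Along a subsequence there are integers $a_i\to\infty$ such that $\ell^{a_i}v_i'$ tends to a nonzero $w\in\mathfrak n_\ell'$. The eigenvalues of $v_i'$ are constant, so $w$ is nilpotent.

Fix $t\in\mathbb Q_\ell$ and put $s_i=t\ell^{a_i}$. For large $i$, equation (4.2.a) gives
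$$\theta_i(\sigma_{s_i})=h_i\cdot\nu_i\exp(s_iv^N)\nu_i^{-1},\qquad h_i=\exp(s_iv^c)\exp(s_iv_i')\longrightarrow\exp(tw).$$
The second factor lies in $N$ for large $i$. The point $\tilde x_i\theta_i(\sigma_{s_i})$ lies on $\sigma_{s_i}\tilde Z$, which is $N$-stable. So $\tilde x_ih_i\in\sigma_{s_i}\tilde Z$.

Let $U\subset U_\Sigma$ be an open subgroup. The set $\tilde ZU$ is closed, and it is stable under an open subgroup of $\mathrm{Gal}_K$. Since $\sigma_{s_i}\to1$ and $h_i\to\exp(tw)$, we get $\tilde x_i\exp(tw)\in\tilde ZU$ for large $i$. By density,
$$\tilde Z\exp(tw)\subset\bigcap_U\tilde ZU=\tilde Z .$$
This holds for all $t$, so $\exp(\mathbb Q_\ell w)\subset P$.

Choose an almost simple factor $H$ of $M_\ell^{\mathrm{geo}}$ in which $w$ has a nonzero component. Then $\exp(\mathbb Q_\ell w)$ acts unboundedly on $\operatorname{Lie}H$ and normalises the open subgroup $P\cap H(\mathbb Q_\ell)$. By Lemma 3.1.1, $H$ is a factor of $N$. This contradicts $w\in\mathfrak n'_\ell$. ∎

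*Proof of Proposition 4.1.1.* Put $\tilde y_i=\tilde x_i\nu_i\in\tilde Z(\Omega)$. The Galois action on $\tilde y_i$ is given by $\nu_i^{-1}\theta_i\nu_i$, whose derivative is $v\mapsto v^c+v^N+v_i'$. These derivatives are bounded by Lemma 4.2.2. So there is a single finite extension $K'/K$ such that $\nu_i^{-1}\theta_i(\mathrm{Gal}_{K'})\nu_i\subset U_\Sigma$ for all $i$.

Choose a smooth variety $F$ over a finite field, with function field $K'$, over which $x$ extends. Each $\mathrm{pr}(\tilde y_i)$ then extends to a morphism $F\to\mathcal A$ whose abelian scheme is prime-to-$p$ isogenous to that of $x$. By Lemma 2.4.2, the points $\mathrm{pr}(\tilde y_i)$ form a finite set.

Hence infinitely many $\tilde y_i$ lie in a single orbit $\tilde y\Gamma$. For these $i$ we have $x_i\in\mathrm{pr}(\tilde y\Gamma N)=\mathrm{pr}(\tilde yN)$, so this set is dense. ∎

## 5. Proof of the main results

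We prove Theorem I in §5.1. In §5.2 we show that it fails for the full prime-to-$p$ Hecke orbit, and in §5.3 we turn to Shimura varieties of Hodge type.

### 5.1. Proof of Theorem I

Part (1) follows from part (2) and Proposition 2.3.2, so we prove (2). We may assume that $\Omega$ is the algebraic closure of a finitely generated field $K$ over which $x$ and $Z$ are defined.

**5.1.1.** Suppose first that $x\in C(\Omega)$ for a central leaf $C\subset\mathcal A_k$. This is automatic when $\Omega=k$. Take $\tilde Z$, $N$ and $\tilde y$ as in Section 4.

Let $\tilde Y'$ be the closure in $\mathrm{pr}^{-1}(C)$ of the image of the generic point of $\tilde Z$, and put $Y'=\mathrm{pr}(\tilde Y')$. Then $\tilde Y'$ is an $N$-stable irreducible component of $\mathrm{pr}^{-1}(Y')$. Let $Y$ be the open subset of the normalisation of $Y'$ that is smooth and unramified over $C$. The stabiliser of $\tilde Y'$ acts on the normalisation of $\tilde Y'$. It preserves the preimage $\tilde Y$ of $Y$, because Hecke correspondences are étale.

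Since $Z$ dominates $Y'$ and $K$ is finitely generated, the groups $M_\ell(Y)$ are the groups $M_\ell$ of §4.1. So $(Y,N)$ is a Hecke pair.

Move $\tilde y$ within its $N$-orbit so that it lies above the smooth locus of $Y'$. It then gives a point $y\in Y(\Omega)$ such that the image of $O(y)$ is dense in $Z$. Theorem II gives $\dim Z\le\delta(N)$.

Choose a finitely generated $k$-algebra $R\subset\Omega$ such that $y\in Y(R)$, and such that $Z$ has a closed model $\mathcal Z\subset\mathcal A_R$ with geometrically integral fibres of dimension $\dim Z$. Let $b$ be a closed point of $\operatorname{Spec}R$. The correspondences on $Y$ are finite étale, so $\mathcal Z_b$ contains the image of $O(y_b)$. By Theorem II, the closure of this image is Tate-linear of dimension $\delta(N)\ge\dim\mathcal Z_b$. It therefore equals $\mathcal Z_b$.

**5.1.2.** In general, let $C(x)\subset\mathcal A_\Omega$ be the leaf of $x$. Over $\Omega$, a polarised $p$-divisible group is determined up to quasi-isogeny by its Newton polygon. So there are a leaf $C\subset\mathcal A_k$, a point $x'\in C(\Omega)$, and a polarised $p$-power quasi-isogeny $f:A_x\to A_{x'}$. Choose $m$ such that $p^mf$ and $p^mf^{-1}$ are isogenies.

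The pairs of points related by such a quasi-isogeny, for this $m$, form a closed subset $\mathcal T\subset\mathcal A\times\mathcal A$. Both projections from $\mathcal T\cap(C(x)\times C_\Omega)$ have finite fibres. Indeed, the homomorphisms between two fixed $p$-divisible groups form a finitely generated $\mathbb Z_p$-module, and the kernel of $p^mf$ depends only on the class of $p^mf$ modulo $p^{2m}$.

Apply the same Hecke operators to $x$ and $x'$, and take a suitable component of the closure of the resulting pairs. This gives an irreducible $B\subset\mathcal T_\Omega$ that is dominant and generically finite over $Z$. It is also dominant and generically finite over a variety $Z'$ in which the points of the $\Sigma$-Hecke orbit of $x'$ are dense.

Spread out $B$, $Z$ and $Z'$. A general closed fibre $\mathcal Z_b$ has the same dimension as $\mathcal Z'_b$, and the two abelian schemes become isogenous over a generically finite cover of $B_b$. Moreover $\mathcal Z_b$ lies generically in a leaf. This is because leaves are detected by a truncation of the $p$-divisible group of bounded level [Oo, §§1, 3], so that lying in a leaf is a constructible condition. By §5.1.1,
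$$\dim\mathcal Z_b=\dim\mathcal Z_b'=\delta(\mathcal Z'_b)=\delta(\mathcal Z_b).$$
So $\mathcal Z_b$ is Tate-linear by Proposition 2.3.2. ∎

### 5.2. Infinitely many primes

Lam and Shankar [LS] expected the statement for all primes to fail over $k$, on the basis of an example of Shankar–Tsimerman [ST]. The following counting argument is in the spirit of that example.

**Proposition 5.2.1.** *Let $E$ be an ordinary elliptic curve over $k$ with level $n$ structure. The prime-to-$p$ Hecke orbit of $E^6$ in $\mathcal A_{6,n}$ has a subset whose closure is irreducible and not Tate-linear.*

*Proof.* Let $\pi$ be the Frobenius of $E$ over a field of definition $\mathbb F_q$, and put $f_r=(\pi^r-\bar\pi^r)/(\pi-\bar\pi)\in\mathbb Z$. Then $f_r$ is prime to $p$ and congruent to $r$ modulo $n$, and $\pi^r=f_r\pi-qf_{r-1}$. Since $\pi/\bar\pi$ is not a root of unity, we have $|f_r|\gg q^{r/2}$ for infinitely many $r\equiv1\pmod n$. We consider only these $r$.

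Let $J_r$ be the set of $j$-invariants of quotients of $E$ by cyclic subgroups of order $|f_r|$. As $\pi^r$ is a scalar on $E[f_r]$, we have $J_r\subset\mathbb F_{q^r}$. There are at least $|f_r|$ such subgroups. The number of them with a given quotient is at most the number of endomorphisms of $E$ of degree $f_r^2$, which is $|f_r|^{o(1)}$. So $|J_r|\ge q^{r(1/2-o(1))}$.

By the Cauchy–Schwarz inequality, the equation
$$j_1+j_2+j_3=j_4+j_5+j_6\tag{5.2.a}$$
has at least $|J_r|^6/q^r\ge|J_r|^3q^{r(1/2-o(1))}$ solutions in $J_r^6$. Each solution gives a point of $\mathcal A_{1,n}^6$ whose product abelian variety lies in the Hecke orbit of $E^6$. A fixed subvariety of $\mathbb A^6$ of dimension at most $3$ contains only $O(|J_r|^3)$ points of $J_r^6$. So the closure of all these points has a component $Z$ with $\dim Z\ge4$.

The geometric monodromy Lie algebra of $Z$ is a semisimple subalgebra of $\mathfrak{sl}_2^6$. Over $\overline{\mathbb Q}_\ell$ it is thus a sum of $s$ copies of $\mathfrak{sl}_2$, supported on disjoint sets of coordinates, and $\delta(Z)=s$.

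Suppose that the image of $Z$ in $\mathcal A_{6,n}$ is Tate-linear. Then $s=\dim Z\ge4$, so one of these sets is a single coordinate. The projection that forgets this coordinate has an image with $\delta=s-1$, hence of dimension at most $s-1$. But this projection is quasi-finite on $Z$ by (5.2.a), a contradiction. ∎

### 5.3. Consequences for Shimura varieties of Hodge type

*Proof of the Corollary.* Theorem I, applied to the image of $Z$ in $\mathcal A_k$, gives $\dim Z=\delta(Z)$. Choose a smooth point $z\in Z(k)$ in the orbit of $x$. We have $M_\ell(Z)\subset G_{\mathbb Q_\ell}$. We claim that every eigenvalue different from $1$ of $\pi_z$ on $\operatorname{Lie}G_{\mathbb Q_\ell}$ occurs on $\operatorname{Lie}M_\ell(Z)$ with the same multiplicity.

In case (1) this is clear. In case (2), a power of $\pi_z$ is conjugate to a power of $\pi_x$, so by (M1) the hypothesis also holds at $z$. The characteristic polynomial of $\pi_z$ on $\operatorname{Lie}M_\ell(Z)$ is rational by §2.1. It is not a power of $T-1$, because $\delta(Z)>0$. So it is divisible by the irreducible factor, which proves the claim.

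Let $D'\to D$ be a smooth alteration. Then $M_\ell(D')\subset G_{\mathbb Q_\ell}$, and by Lemma 2.2.2 we may compute $\delta(D')$ at a point above $z$. Proposition 2.3.2 and the claim give
$$\dim D\le\delta(D')\le\delta(Z)=\dim Z .$$
Hence $Z=D$. ∎

**Remark 5.3.1.** Let $x$ lie in a $\mathbb Q$-non-basic Newton stratum, and choose $\ell\ne p$ at which $G$ is split. By [vH, Cor. 3.2.6], the components of the closure of the $G(\mathbb Q_\ell)$-orbit of $x$ satisfy condition (1) of the Corollary. So this closure is a union of components of the leaf. For ordinary $x$ this gives van Hoften's theorem, since the prime-to-$p$ Hecke operators permute the components of $\mathrm{Sh}_G$ transitively.

Suppose moreover that $G^{\mathrm{ad}}$ is absolutely simple of type $A$ or $D$. Then $W$ is transitive on the roots, so Lemma 2.2.1(2) shows that the points satisfying condition (2) are dense in every non-basic leaf.
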